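# Almost all columns of the decomposition matrix of a symmetric group block are given by the canonical basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** James conjectured that the decomposition matrix of a $p$-block of weight $w<p$ of a symmetric group is obtained by putting $q=1$ in the canonical basis of a Fock space. This is known to fail already for $w$ of order $(\log p)^2$. We prove that it is nevertheless true for almost all columns as long as $w\le p^{1-\delta}$. In every such block, the proportion of wrong columns is smaller than any fixed power of $1/p$ once $p$ is large.

## 1 Introduction

Let $\Delta(q)$ be the matrix of the canonical basis of a Fock representation of $U_q(\widehat{\mathfrak{sl}}_e)$. In level one, $\Delta(1)$ gives the decomposition numbers of Hecke algebras and $v$-Schur algebras over $\mathbb C$ [LLT, A, VV]. Yvonne [Y] conjectured a higher-level version which also describes Jantzen filtrations, and its specialization at $q=1$ is now a theorem (see [RSVV]).

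Behind these results lies the problem of computing the decomposition numbers of symmetric groups in characteristic $p$. James [Jam] conjectured that $\Delta(1)$, with $e=p$, solves it for all blocks of weight $w<p$. This holds for $w\le4$ [Ri, F1, F2] and for Rouquier blocks [CT]. Williamson [Wi] disproved the conjecture. Goertzen, Lacabanne, Tubbenhauer and Vaz [GLTV] have found counterexamples of weight $O((\log p)^2)$ for every large $p$. As a statement about whole blocks, the conjecture thus breaks down very early.

We show that, column by column, it survives almost up to the predicted bound. For every $m$ and every block, the proportion of columns which differ from those of $\Delta(1)$ is at most $C_m\,p\,(w/p)^m$ (Theorem 2.2). No assumption is made on the core of the block.

The closest earlier results concern $\Delta(q)$ itself. Chuang, Miyachi and Tan [CMT] computed the canonical basis vectors of partitions whose $w$ hooks are pairwise far apart. Such partitions are typical only for $w\ll\sqrt p$. Fayers [F3] proved a general runner removal theorem for $\Delta(q)$, and a companion theorem on the Mullineux map. We borrow the bead movements of [CMT] and the ordering of [F3], and our cuts are modelled on Fayers' invariant $\mathfrak L_k$. In characteristic $p$, explicit families of columns are found in [GW, HT], and a product formula for non-adjacent residues is proved in [BS].

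The proof has three steps. A counting argument shows that the runners of a typical partition fall into clusters of bounded size. We then show that the Mullineux map moves the hooks of such a partition only locally. Finally, parabolic induction expresses the corresponding column as a product over the clusters. Each factor is a problem of bounded rank, to which the theorem of Andersen, Jantzen and Soergel [AJS] applies.

**Notation 1.1.** Throughout, $p$ is a prime and $\lambda^\dagger$ is the conjugate of the partition $\lambda$. Intervals are intervals of integers. We write $\mathrm{Sym}$ for the ring of symmetric functions over $\mathbb Q$, with its usual elements $s_\lambda,e_k,p_k$. The adjoint of multiplication by $p_k$ is $p_k^\perp$. ◇

# PART A: Statement of results

## 2 Statement of results

### 2.1 James's conjecture

For partitions $\lambda,\mu$ of the same integer, with $\mu$ $p$-regular, let $d_{\lambda\mu}=[S^\lambda:D^\mu]$ be the decomposition number of the symmetric group in characteristic $p$. Let $\Delta_{\lambda\mu}(q)$ be the coefficient of $\lambda$ in the canonical basis vector labelled by $\mu$ in the level one Fock space of $U_q(\widehat{\mathfrak{sl}}_p)$. A block consists of the partitions with a given $p$-core and a given $p$-weight $w$.

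**Definition 2.1.** A $p$-regular partition $\mu$ is *exceptional* if $d_{\lambda\mu}\ne\Delta_{\lambda\mu}(1)$ for some $\lambda$. ◇

James's conjecture says that there is no exceptional partition if $w<p$. If $\mu$ is not exceptional, the projective cover of $D^\mu$ has character $\sum_\lambda\Delta_{\lambda\mu}(1)\chi^\lambda$, which is computed by the algorithm of [LLT].

### 2.2 Statement of theorems

**Theorem 2.2.** *For every integer $m\ge1$ there is a constant $C_m$ with the following property. For every prime $p$ and every $p$-block of a symmetric group, of weight $w$, the proportion of exceptional partitions among the $p$-regular partitions of the block is at most*
$$C_m\,p\,(w/p)^m .$$

Taking $m\ge(a+1)/\delta$ gives the following.

**Corollary 2.3.** *Let $\delta>0$ and $a>0$. In all blocks of weight $w\le p^{1-\delta}$, James's formula holds for all columns of the decomposition matrix except a proportion $O_{\delta,a}(p^{-a})$.* □

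The good columns can be recognized on the abacus. In Definition 5.1 we introduce a combinatorial condition called $m$-sparseness. Theorem 2.2 follows from an estimate for the number of non-sparse partitions (Proposition 5.2) and from the next result.

**Theorem 2.4.** *For every $m\ge 1$ there is $p_0(m)$ such that, if $p\ge p_0(m)$, no $p$-regular partition $\mu$ with $\mu^\dagger$ $m$-sparse is exceptional.*

**Remark 2.5.** If $w<p$, no hook length in the block is divisible by $p^2$. The Jantzen–Schaper formula then has the same matrix $J$ as in characteristic zero, and $\Delta'(1)=J\Delta(1)$ by [Ry, Y]. Hence, for non-exceptional $\mu$, the Jantzen filtration satisfies $\sum_{i>0}[S^\lambda(i):D^\mu]=\Delta'_{\lambda\mu}(1)$. So in these columns the analogue of Yvonne's conjecture for symmetric groups holds to first order at $q=1$. ◇

**Remark 2.6.** Our results concern columns, that is, projective characters. We do not prove the corresponding statement for irreducible Brauer characters, and we do not determine the individual Jantzen layers. Theorem 2.2 gives no information when $w$ is comparable to $p$. ◇

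# PART B: Tools for the proof of Theorem 2.2

## 3 Combinatorics of abaci

### 3.1 Movements and marks

We represent a partition $\lambda$ by the set $\{\lambda_i+N-i\mid i\ge1\}$, with $N$ large. Its elements are *beads*, the other integers are *gaps*, and the classes modulo $p$ are *runners*.

More generally, let $A$ be a set of $e\ge1$ runners. A *configuration on $A$* is a set of positions on these runners which contains all sufficiently small ones and no sufficiently large ones. Numbering the positions of $A$ consecutively turns it into a partition on an abacus with $e$ runners. The restriction of a configuration $\nu$ to $A$ is denoted by $\nu_A$.

The *origin* $c_a$ of a runner $a$ is its first gap in the core of $\nu$. Let $\nu^{(a)}$ be the component of the quotient carried by $a$. A box of content $j$ in $\nu^{(a)}$ corresponds to moving a bead from $x-p$ to $x$, where $x=c_a+jp$. We call it a *movement at $x$*. The weight of $\nu$ is the number of its movements. Let $M_\nu(x)$ be the number of movements at $x$, and put $n_y(\nu)=\sum_{x\le y}M_\nu(x)$. For $x$ on the runner $a$,
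$$\mathbf 1_{x\in\nu}=\mathbf 1_{x<c_a}+M_\nu(x)-M_\nu(x+p).\tag{1}$$
If a runner carries movements, their positions form a progression of step $p$ through its origin.

The *marks* of the runner $a$ are the positions $c_a+jp$ with $-(\nu^{(a)})^\dagger_1\le j\le\nu^{(a)}_1$. They are the positions of its movements together with one more position at each end. If there is no movement, the origin is the only mark.

The *sign* of a position $x$ is $\mathbf 1_{x-p\in\nu}-\mathbf 1_{x\in\nu}$. Only marks have non-zero sign, and a mark without a movement has sign $+1$. The sum of the signs on $[x,\infty)$ is the number of beads in $[x-p,x)$.

We call $\nu$ *restricted* if, for every bead $x$, there is a bead in $[x-p,x)$. This means that the associated partition is $e$-restricted. Equivalently, the sum of the signs on $[x,\infty)$ is positive whenever $x$ has sign $-1$.

**Example 3.1.** Suppose the origins are $0,\dots,p-1$, as in the principal block. A runner with origin $c$ and component $(2)$ has movements at $c,c+p$ and marks $c-p,c,c+p,c+2p$. No origin lies beyond $c+p$, so the marks following this movement all belong to runners which carry movements. For this reason we measure distances by counting marks rather than origins. ◇

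Write $\nu\preceq\kappa$ if $\nu$ and $\kappa$ have the same core and weight and $n_y(\nu)\ge n_y(\kappa)$ for all $y$. This is the ordering of [F3, §2.6], and conjugation reverses it. We also use the *lexicographic* order, in which $\nu<\kappa$ if the largest position where they differ is a bead of $\kappa$. By (1), $\nu\prec\kappa$ implies $\nu<\kappa$.

### 3.2 The Mullineux map and cuts

Let $\nu$ be restricted on $A$. Let $\nu^*$ be the configuration with the same core whose partition is the Mullineux image of $\nu^\dagger$. If $e=1$, then $\nu$ is a core and we put $\nu^*=\nu$. The map $\nu\mapsto\nu^*$ is the residue-preserving isomorphism from the crystal of $e$-restricted partitions to that of $e$-regular partitions [FK, Br]. We have $\nu\preceq\nu^*$ (see §4.1).

**Definition 3.2.** An integer $y$ is a *cut* of $\nu$ if $n_y(\nu^*)=n_y(\nu)$. ◇

### 3.3 Two commuting crystals

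Fix $y$ and call $(y+(i-1)p,\,y+ip]$ the *row* $i$. A configuration then becomes a $0$–$1$ matrix, on which we have two families of raising operators.

* The *horizontal* operators move a bead one step to the left inside a row. They follow the signature rule in which a row reading (gap, bead) on two adjacent runners is cancelled by a row of smaller index reading (bead, gap). On restricted configurations they are $e-1$ of the $e$ usual crystal operators.
* The *vertical* operator $E_i$ moves a bead from row $i$ to row $i-1$. Read the signs of row $i$ in increasing order of position and cancel pairs $-+$. Then $E_i$ acts at the first surviving $-$. The number of surviving signs $-$ is denoted by $\varepsilon_i$.

Each family defines a normal crystal of type $A$. The two families commute, and each preserves the string lengths of the other. A matrix killed by all raising operators has left-justified rows of weakly decreasing lengths, so it is a core. These facts are the crystal form of skew Howe duality; see [vL].

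**Lemma 3.3.** *Let $\nu$ be restricted, and let $\nu^0$ be obtained from it by horizontal operators. Then $y$ is a cut of $\nu$ if and only if it is a cut of $\nu^0$.*

*Proof.* Up to a constant depending on the core, $n_y(\nu)$ equals $\sum_{i<0}|i|\,g_i$, where $g_i$ is the number of gaps in row $i$. A horizontal operator changes no $g_i$. Neither does the crystal operator of the same residue acting on $\nu^*$. □

## 4 The canonical basis and Weyl modules

### 4.1 Vacuum vectors

Fix a set $A$ of $e$ runners and a core on it. Identify a configuration $\nu$ with the element $\bigotimes_a s_{\nu^{(a)}}$ of $\bigotimes_{a\in A}\mathrm{Sym}$. Let $D_k$ be the sum of the operators $p_k^\perp$ on all the factors. A *vacuum vector* is a homogeneous element killed by all $D_k$, $k\ge1$. A product of vacuum vectors on disjoint sets of runners is a vacuum vector.

For restricted $\nu$ put $G(\nu)=\sum_\kappa\epsilon(\kappa)\Delta_{\kappa^\dagger\nu^\dagger}(1)\,\kappa$. Here $\Delta$ is taken for $\widehat{\mathfrak{sl}}_e$ and $\epsilon$ is the $e$-sign. If $e=1$, put $G(\nu)=1$. We use two known facts.

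* **(G1)** The $G(\nu)$ form a basis of the space spanned by the vacuum vectors. Indeed, at $q=1$ the canonical basis spans $\mathbb Q[p_k: e\nmid k]$ [LLT], and the Murnaghan–Nakayama rule identifies $p_{ke}^\perp$ with $D_k$.
* **(G2)** Every term $\kappa$ of $G(\nu)$ satisfies $\nu\preceq\kappa\preceq\nu^*$, and both $\nu$ and $\nu^*$ occur [LLT, Theorem 7.2], [F3, Lemma 3.6].

**Lemma 4.1.** *Let $\mu$ be restricted. Suppose that $\mu$ is the lexicographically smallest term of a vacuum vector $f$, and that $n_y(\kappa)\ge n_y(\mu)$ for all terms $\kappa$ of $f$. Then $y$ is a cut of $\mu$.*

*Proof.* Write $f=\sum c_\nu G(\nu)$. By (G2), the smallest $\nu$ with $c_\nu\neq0$ is the smallest term of $f$, so $c_\mu\ne0$. Among the $\nu$ with $c_\nu\ne0$, choose one with $n_y(\nu^*)$ minimal and, subject to this, with $\nu^*$ lexicographically largest. By (G2), $\nu^*$ occurs in no other summand, so it is a term of $f$. Hence $n_y(\mu^*)\ge n_y(\nu^*)\ge n_y(\mu)$. The opposite inequality follows from $\mu\preceq\mu^*$. □

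**Corollary 4.2.** *Suppose that $A$ is the disjoint union of sets $A_j$, that each $\mu_{A_j}$ is restricted, and that $y$ is a cut of each $\mu_{A_j}$. Then $y$ is a cut of $\mu$.*

*Proof.* Take $f=\prod_jG(\mu_{A_j})$. □

### 4.2 Cohomology of line bundles

Let $p$ be odd. Let $\mathbf G$ be either $GL_N$ in characteristic $p$ or Lusztig's quantum $GL_N$ at a complex primitive $p$-th root of unity. We treat both cases together, using [Jan, II.4–6] and [APW].

Put $\rho=(N-1,\dots,0)$. We label a polynomial dominant weight by its sum $\nu$ with $\rho$, that is, by the decreasing sequence of its non-negative beads. Let $W(\nu)$, $\nabla(\nu)$ and $L(\nu)$ be the Weyl, induced and simple modules. For restricted $\mu$ we have, by [Gr, §6.6] and [VV],
$$[W(\lambda):L(\mu)]=d_{\lambda^\dagger\mu^\dagger}\quad\text{or}\quad\Delta_{\lambda^\dagger\mu^\dagger}(1),\tag{2}$$
according to the case.

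For any $N$-tuple $\gamma$ of non-negative integers, let $H(\gamma)=R\,\mathrm{Ind}_{\mathbf B}^{\mathbf G}(\gamma-\rho)$, where $\mathbf B$ is the negative Borel subgroup. If $\nu$ is strictly decreasing and $\nu^{\rm op}$ is its reverse, Kempf's theorem and Serre duality give
$$H(\nu)=\nabla(\nu),\qquad H(\nu^{\rm op})\bigl[\tbinom N2\bigr]=W(\nu).$$

Extend $\preceq$ to tuples as follows. We write $\gamma\preceq\gamma'$ if the two tuples have the same sum and the same multiset of residues, and if for every $y$ the number of pairs $(i,k)$ with $k\ge0$ and $\gamma_i-kp>y$ is no larger for $\gamma$ than for $\gamma'$. A *contraction* replaces two entries $u>v$ by $u-jp$ and $v+jp$, where $0<jp<u-v$. It strictly lowers the multiset of entries for $\preceq$, and it lowers $\sum\gamma_i^2$.

Below, "generated" means generated as a triangulated subcategory. The next two lemmas are Andersen's proof of strong linkage [An], in the form we need.

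**Lemma 4.3.** *If $\gamma_i=\gamma_{i+1}$, then $H(\gamma)=0$. If $\gamma_i>\gamma_{i+1}$, let $s_i\gamma$ be obtained by exchanging these entries. There is a morphism $H(s_i\gamma)[1]\to H(\gamma)$ whose cone lies in the category generated by the $H(\gamma')$, where $\gamma'$ is obtained by contracting these two entries. For each contraction, the two new entries may be placed in whichever order we wish.*

*Proof.* For $N=2$ the morphism is $W(\gamma)\to\nabla(\gamma)$. By linkage, the composition factors of its kernel and cokernel are labelled by contractions of $\gamma$. These simple modules lie in the category generated by any choice of one Weyl or induced module for each such label. The general case follows by inducing from a minimal parabolic subgroup. □

**Lemma 4.4.** *(a) Fix a segment of consecutive places in $\gamma$. Then $H(\gamma)$ lies in the category generated by the $H(\gamma')$, where $\gamma'$ is strictly decreasing on the segment and is obtained by permutations and contractions inside it. The same holds with "increasing".*

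*(b) Every composition factor $L(\kappa)$ of the cohomology of $H(\gamma)$ satisfies $\kappa\preceq\gamma$.*

*Proof.* For (a), use Lemma 4.3 and induction on $\sum\gamma_i^2$, then on the number of inversions.

For (b), use induction on $\sum\gamma_i^2$. By (a) we may assume that $\gamma$ is strictly decreasing. Composing morphisms from Lemma 4.3 gives a map $W(\gamma)\to\nabla(\gamma)$ whose kernel and cokernel have only factors $L(\kappa)$ with $\kappa\prec\gamma$. This map is therefore non-zero, and its image is $L(\gamma)$. □

**Corollary 4.5.** *If $\mu$ is restricted and $[W(\lambda):L(\mu)]\ne0$, then $\mu\preceq\lambda\preceq\mu^*$.*

*Proof.* In the quantum case this is (G2). In characteristic $p$, tensoring with the sign representation gives $d_{\lambda^\dagger\mu^\dagger}=d_{\lambda\mu^*}$ [FK]. Apply (2) and Lemma 4.4(b) to both sides. □

# PART C: Proof of Theorem 2.2

Section 5 shows that almost all partitions are sparse. Section 6 shows that a sparse partition has many cuts. Section 7 proves a product formula, and Section 8 puts these together.

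**Notation for Part C.** Fix $m\ge1$ and put
$$K=m^2,\qquad S(T)=\bigl(2T(m+1)+1\bigr)^{2m},\qquad T_0=2K+1,\qquad Q=m\,S(T_0),$$
$$R=(2Q+4)\bigl((2m+1)(2T_0+1)\bigr)^{S(T_0)},$$
$$T_1=K+2KR^3,\qquad T_2=(Q+3)T_1,\qquad T_3=(K+1)(T_2+1).$$
These numbers depend only on $m$, and $T_0\le T_1\le T_2\le T_3$. From now on, columns are labelled by restricted partitions, as in (2). ◇

## 5 Sparse partitions

Let $\mu$ be a partition. Two positions are *$T$-close* if they lie in an interval containing at most $T$ marks of $\mu$. Let $\Gamma_T$ be the graph on the $p$ runners in which two runners are joined if a mark of one is $T$-close to a movement of the other.

**Definition 5.1.** The partition $\mu$ is *$m$-sparse* if the following conditions hold.

* **(S1)** Each runner carries fewer than $m$ movements.
* **(S2)** An interval with at most $T_3$ marks contains movements of fewer than $m$ runners.
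* **(S3)** For $T=T_0$ and $T=T_3$, each component of $\Gamma_T$ has at most $S(T)$ vertices. ◇

For sparse $\mu$, an interval with at most $T_3$ marks contains at most $K$ movements.

**Proposition 5.2.** *In a block of weight $w$, the proportion of partitions which are not $m$-sparse is $O_m\bigl(p\,(w/p)^m\bigr)$.*

*Proof.* Fix the core, and let $a_w$ be the number of partitions of weight $w$, with $a_w=0$ for $w<0$. Taking the logarithmic derivative of $\sum a_wt^w=\prod_k(1-t^k)^{-p}$ gives $wa_w\ge pa_{w-1}$. Hence $a_{w-m}\le(w/p)^ma_w$. It is thus enough to encode each non-sparse $\mu$ by a partition $\mu'$ of weight $w-m$ and one of $O_m(p)$ further data.

To *trim* a runner is to delete the last box of the last row of its component. This can be undone in at most two ways. Trimming creates no new mark. After a runner is trimmed once, the positions of all its former movements are still marks.

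Suppose that (S1) fails. Trim an offending runner $m$ times. Then $\mu$ is recovered from $\mu'$ in at most $2^mp$ ways.

Suppose that (S1) holds and (S2) fails. Trim $m$ offending runners once each. Their offending movements lie at marks of $\mu'$, in an interval with at most $T_3$ such marks. There are at most $(m+1)p$ choices for the first of these positions and $T_3$ choices for each of the others. The positions determine the runners.

Suppose that (S1) holds and (S3) fails for $T$. Each runner has at most $m+1$ marks, so the degrees in $\Gamma_T$ are at most $2T(m+1)$. Hence $\Gamma_T$ contains a path $b_0,\dots,b_{2m}$ with distinct vertices. Call the step from $b_{j-1}$ to $b_j$ *forward* if a movement of $b_j$ is $T$-close to a mark of $b_{j-1}$. Reversing the path if necessary, we may assume that at least $m$ steps are forward. Trim $b_j$ once for $m$ of the forward steps.

For each step there are now a mark $u$ of $b_{j-1}$ in $\mu$ and a mark $u'$ of $b_j$ in $\mu'$ which are $T$-close. For a forward step, this holds because movements remain marks. For any other step, it holds because $b_j$ was not trimmed.

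We record $b_0$ and the components of $\mu$ on $b_0,\dots,b_{2m}$. For each step we also record which mark of $b_{j-1}$ is $u$, and which of the at most $2T$ marks of $\mu'$ nearest to $u$ is $u'$. These $O_m(p)$ possible data, together with $\mu'$, determine the runners $b_j$ successively, and hence $\mu$. □

## 6 Cuts of sparse partitions

### 6.1 Two criteria

**Lemma 6.1.** *Let $\mu$ be restricted on $A$. Suppose that $(y-p,y]$ contains no movement and at least $n_y(\mu)$ origins. Then $y$ is a cut of $\mu$.*

*Proof.* Put $k=n_y(\mu)$. Split $A$ into $A^-,A^0,A^+$ according as the origin is $\le y-p$, in $(y-p,y]$, or $>y$. The runners of $A^0$ carry no movement. Those of $A^-$ carry the $k$ movements $\le y$, and no others.

There is no gap $\le y-p$ on $A^+$, and no bead $>y-p$ on $A^-\cup A^0$. So if $x$ is a bead on $A^+$ and $x-p$ is a gap, every bead in $[x-p,x)$ lies on $A^+$. Hence $\mu_{A^+}$ is restricted.

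Let $X_a$ be the alphabet of the runner $a$, and let $Z$ be a further alphabet. The element
$$F=\prod_{a\in A^-}s_{\mu^{(a)}}[X_a-Z]$$
is a polynomial in the differences $p_r[X_a]-p_r[Z]$, so it is a vacuum vector in these alphabets.

Choose $k$ runners of $A^0$, with alphabets $Z_1,\dots,Z_k$. Expand $F$ in the products $e_{\kappa_1}[Z]\cdots e_{\kappa_k}[Z]$ with $\kappa_1\ge\dots\ge\kappa_k\ge0$, and replace each such product by
$$\frac1{k!}\sum_{\sigma\in\mathfrak S_k}\ \prod_{i=1}^k e_{\kappa_{\sigma(i)}}[Z_i].$$
The operator $p_r^\perp$ is a derivation sending $e_j$ to $(-1)^{r-1}e_{j-r}$. So the replacement commutes with $D_r$, and we obtain a vacuum vector $\tilde F$ on $A^-\cup A^0$.

Each term of $\tilde F$ has subpartitions of the $\mu^{(a)}$ on $A^-$ and single columns on $A^0$. Thus all its $k$ movements are $\le y$. The only term in which all the columns are empty is $\mu_{A^-\cup A^0}$. Every other term has a bead $>y-p$, so it is lexicographically larger. Now apply Lemma 4.1 to $\tilde F\cdot G(\mu_{A^+})$, omitting the second factor if $A^+$ is empty. □

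In general there may be no origin near $y$, as in Example 3.1. The double crystal allows us to create some.

**Lemma 6.2.** *Let $\mu$ be restricted on $A$, and define the rows with respect to $y$. Suppose that:*

1. *the sum of the signs on any interval is at least $-K$;*
2. *the movements lie in at most $R$ rows;*
3. *some interval $(x,y]$ inside row $0$ contains no movement and at least $T_1$ marks.*

*Then $y$ is a cut of $\mu$.*

*Proof.* Put $C=KR^3$, so that $T_1=K+2C$. Apply vertical raising operators to $\mu$ until a vertically highest configuration $b$ is reached. Each $E_i$ deletes one movement in row $i$. So only the at most $R$ indices of condition 2 can occur.

We first show that there are at most $C$ steps. Work in the crystal of the semisimple Lie algebra $\mathfrak g$ of type $A$ whose simple roots are these indices. Let $\Lambda$ be the weight of $b$, and let $\varrho$ be the half sum of the positive roots of $\mathfrak g$. By condition 1, $\varepsilon_i(\mu)\le K$ for all $i$. By the tensor product rule, $K\varrho+\operatorname{wt}\mu$ is then a highest weight of $V(K\varrho)\otimes V(\Lambda)$. It is therefore the sum of $\Lambda$ and a weight of $V(K\varrho)$. So the height of $\Lambda-\operatorname{wt}\mu$ is at most that of $2K\varrho$, which is at most $KR(R+1)(R+2)/6\le C$.

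Next we show that $E_0$ is never used. Suppose that it has not been used so far. Each previous step has changed at most one sign of row $0$, by one unit. The interval $(x,y]$ still contains no movement, hence no negative sign. Any final segment of row $0$ which contains $(x,y]$ has sum at least $T_1-K-C=C$. So all final segments have non-negative sum, which means that $\varepsilon_0=0$.

The same estimate shows that, in $b$, row $-1$ has at least $C$ more beads than row $0$.

Now apply horizontal raising operators to $b$ until we reach a core $b^0$. Apply the same operators to $\mu$, and call the result $\mu^0$. By §3.3, $b^0$ is obtained from $\mu^0$ by the same vertical steps as before. So $\mu^0$ has core $b^0$ and at most $C$ movements, none of them in row $0$. The rows of $b^0$ are left-justified and have the same numbers of beads as those of $b$. Hence $b^0$ has at least $C$ origins in row $0$. By Lemma 6.1, $y$ is a cut of $\mu^0$, and by Lemma 3.3 it is a cut of $\mu$. □

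### 6.2 Existence of cuts

In this subsection $\mu$ is a $p$-restricted $m$-sparse partition. A *group* is a component of $\Gamma_{T_0}$. The weight of $\mu$ on a group is at most $Q$.

**Lemma 6.3.** *If $A$ is a non-empty union of groups, then $\mu_A$ is restricted and the sum of its signs on any interval is at least $-K$.*

*Proof.* Let $x$ be a position of sign $-1$ on $A$. Define a *piece* to consist of the $T_0$ consecutive marks of $\mu$ starting at $x$, or of all the remaining marks if there are fewer. Since $x$ is a movement, the whole piece lies on $A$.

The piece contains at most $K$ movements, so each initial part of it has sum at least $-K$. A full piece has sum at least $T_0-2K=1$. A shorter piece has positive sum because $\mu$ is restricted.

Start a new piece at the next position of sign $-1$ on $A$, and continue. The signs on $A$ between the pieces are non-negative. Both assertions follow. □

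**Proposition 6.4.** *For every movement $x$ of $\mu$ there is a cut $y\ge x$ such that $[x,y]$ contains at most $T_3$ marks.*

*Proof.* If $[x,\infty)$ contains fewer than $T_3$ marks, take $y$ large. Otherwise, at most $K$ of its first $T_3$ marks carry movements. So among them there are consecutive marks $u_1<\dots<u_{T_2}$ without movements. We show that one of these is a cut.

We use the following observation. For a group $A'$, every movement of $(\mu_{A'})^*$ is within $Qp$ of an origin of $A'$. Hence $y$ is a cut of $\mu_{A'}$ if all marks of $A'$ are $\le y-Qp$. It is also a cut if $A'$ has no movement $\le y$.

*First case: $u_{j+T_1-1}-u_j<p$ for some $j$.* Put $y=u_{j+T_1-1}$ and $U=[y-(Q+1)p,\,y+(Q+1)p]$. Let $A$ be the union of the groups having a mark in $U$.

The marks of a runner form a progression of step $p$, and $U$ contains at least $T_0$ marks. So each of the other groups lies entirely on one side of $U$, and $y$ is a cut for it. By Corollary 4.2 it remains to show that $y$ is a cut of $\mu_A$.

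We apply Lemma 6.2. Condition 1 is Lemma 6.3, and condition 3 holds for the interval $[u_j,y]$. For condition 2, note that $U$ meets at most $2Q+4$ rows. Passing from a set of marks to all the marks of their runners multiplies the number of rows by at most $2m+1$. Passing to all $T_0$-close marks multiplies it by at most $2T_0+1$. A group has at most $S(T_0)$ runners, so the marks of $A$ lie in at most $R$ rows.

*Second case: $u_{j+T_1-1}-u_j\ge p$ for all $j$.* Put $t=u_{T_1}$ and $y=u_{T_2}$. Then $t\ge u_1+p$ and $y\ge t+(Q+2)p$.

The movements of a runner are either all $<u_1$ or all $>y$. Consequently its marks are either all $\le t$ or all $>t$. No edge of $\Gamma_{T_0}$ joins runners of these two kinds. Indeed, at least $T_0$ marks separate a movement $<u_1$ from a mark $>t$, and a movement $>y$ from a mark $\le t$. So each group is of one kind, and the observation shows that $y$ is a cut for it. Corollary 4.2 completes the proof. □

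## 7 A product formula

Let $\mathbf G$ be as in §4.2. Divide the runners into two sets $A$ and $B$. For a set $\nu$ of $N$ non-negative beads, we regard $\nu_A$ and $\nu_B$ as labels for the groups of ranks $N_A=|\nu_A|$ and $N_B=|\nu_B|$.

**Proposition 7.1.** *Let $\mu\preceq\lambda$. Suppose we are given disjoint finite intervals, called windows, each coloured $A$ or $B$, such that:*

* **(W1)** *all movements of $\mu$ and $\lambda$ lie in windows, and $\mu$ and $\lambda$ have equally many in each window;*
* **(W2)** *an origin lying in a window belongs to a runner of the colour of that window;*
* **(W3)** *if $J$ and $J'$ have different colours, then $J+p$ does not meet $J'$.*

*Then $\mu_A\preceq\lambda_A$, $\mu_B\preceq\lambda_B$, and*
$$[W(\lambda):L(\mu)]=[W(\lambda_A):L(\mu_A)]\,[W(\lambda_B):L(\mu_B)].$$

*Proof.* Let $I=\{\nu\mid\mu\preceq\nu\preceq\lambda\}$. For a tuple $\gamma$, let $\sigma(\gamma)$ be the sum of its entries on $A$.

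*Step 1: $\sigma$ is constant on $I$.* If $y$ is outside the windows or is the right end of one, then $n_y(\mu)=n_y(\lambda)$. So $n_y$ is constant on $I$ for such $y$. Hence every $\nu\in I$ satisfies (W1), with the same numbers.

The movements of a runner form a progression of step $p$ through its origin. By (W2) and (W3), they all lie in windows of the colour of the runner. So the number of movements on $A$ is constant on $I$, and therefore so is $\sigma$. Comparing $\mu$ and $\lambda$ window by window also gives $\mu_A\preceq\lambda_A$ and $\mu_B\preceq\lambda_B$.

*Step 2: the number $h(\nu)$ of pairs $(a,b)\in\nu_A\times\nu_B$ with $a<b$ is constant on $I$.* Build $\nu$ from its core by performing first the movements on $B$, then those on $A$.

A movement at $x$ on $B$ increases $h$ by the number of origins of $A$ beyond $x$. By (W2), this depends only on the window of $x$.

A movement at $x$ on $A$ decreases $h$ by the number of beads of $\nu_B$ in $(x-p,x)$. By (1), this number is
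$$\#\{b\in B\mid c_b>x\}+2n_x(\nu_B)-n_{x-p}(\nu_B)-n_{x+p}(\nu_B).$$
If $J$ is the window of $x$, none of $J$, $J-p$, $J+p$ meets a window of colour $B$, and $J$ contains no origin of $B$. So this number depends only on $J$, and not on $x$ or $\nu$. Step 1 now shows that $h(\nu)$ is a constant $h$.

*Step 3: negligible tuples.* Let $\pi$ be the quotient functor by the Serre subcategory generated by the $L(\kappa)$ with $\kappa\not\succeq\mu$. Call a complex *negligible* if $\pi$ kills its cohomology. Call a tuple *admissible* if each $A$-entry having a $B$-entry to its left is

* smaller than all $B$-entries to its left, and
* larger than all $A$-entries to its right.

We claim that $H(\gamma)$ is negligible if $\gamma\preceq\lambda$ is admissible and $\sigma(\gamma)>\sigma(\mu)$. We use induction on the number of pairs formed by a $B$-entry and an $A$-entry to its right.

Suppose there is no such pair. By Lemma 4.4(a) we may assume that the $A$-entries and the $B$-entries are each strictly decreasing. The entries then form a set $\nu\preceq\lambda$ with $\sigma(\nu)\ne\sigma(\mu)$. By Step 1, $\nu\not\succeq\mu$, and the claim follows from Lemma 4.4(b).

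Otherwise, $\gamma$ begins with some $A$-entries, followed by a non-empty segment of $B$-entries and then by an $A$-entry $v$. By Lemma 4.4(a) we may assume that the segment is strictly decreasing. This preserves admissibility, since sorting does not lower the minimum of the segment.

Let $u>v$ be the last entry of the segment. By Lemma 4.3, $H(\gamma)$ lies in the category generated by the complexes obtained on replacing $(u,v)$ by
$$(v+jp,\ u-jp),\qquad 0\le jp<u-v.$$
These tuples are admissible, because $v\le v+jp<u$ and $u-jp>v$. Their value of $\sigma$ is $\sigma(\gamma)+jp$, and they have fewer pairs. The claim follows.

Now let $\nu\in I$, written as a decreasing tuple. It is admissible. Move its $A$-entries to the left by the steps just described, always keeping the term $j=0$. No sorting is needed, there are $h$ steps, and the terms with $j>0$ are negligible by the claim. We obtain a morphism with negligible cone
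$$H(\nu_A,\nu_B)[h]\longrightarrow H(\nu).\tag{3}$$

The same argument applies with all inequalities between entries reversed, with increasing segments, and with the hypothesis $\sigma(\gamma)<\sigma(\mu)$. Starting from $\nu^{\rm op}$, it gives a morphism with negligible cone
$$H(\nu^{\rm op})[N_AN_B-h]\longrightarrow H(\nu_A^{\rm op},\nu_B^{\rm op}).\tag{4}$$

*Step 4: an exact functor.* Let $\mathbf P\supset\mathbf B$ be the parabolic subgroup with Levi factor $GL_{N_A}\times GL_{N_B}$. Let $W'(\nu)$, $\nabla'(\nu)$, $L'(\nu)$ be the Weyl, induced and simple modules of this Levi factor with highest weight $(\nu_A,\nu_B)-\rho$. Up to a fixed determinant twist, they are the outer tensor products of the corresponding modules for $\nu_A$ and $\nu_B$.

Let $\mathcal C$ be the Serre category generated by the $L'(\nu)$ with $\nu_A\preceq\lambda_A$ and $\nu_B\preceq\lambda_B$. On $\mathcal C$, consider the cohomological functor
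$$\Phi^i=\pi\,R^{h+i}\,\mathrm{Ind}_{\mathbf P}^{\mathbf G}.$$
If $\nu\notin I$, then all $\Phi^i$ kill $W'(\nu)$ and $\nabla'(\nu)$, by Lemma 4.4(b). If $\nu\in I$, then (3), (4) and transitivity of induction show that $\Phi^i$ kills both modules for $i\neq0$, and that
$$\Phi^0\nabla'(\nu)\cong\pi\nabla(\nu),\qquad\Phi^0W'(\nu)\cong\pi W(\nu).$$

By induction on $\nu$, we get $\Phi^iL'(\nu)=0$ for $i\ne0$. For $i<0$ use the long exact sequence of $L'(\nu)\hookrightarrow\nabla'(\nu)$, and for $i>0$ use that of $W'(\nu)\twoheadrightarrow L'(\nu)$. Hence $\Phi^0$ is exact, and it kills $L'(\nu)$ for $\nu\notin I$.

Let $\nu\in I$. Then $\Phi^0L'(\nu)$ is a quotient of $\pi W(\nu)$ and a subobject of $\pi\nabla(\nu)$. It is non-zero, because the other composition factors of $\nabla'(\nu)$ contribute only factors $\pi L(\kappa)$ with $\kappa\prec\nu$. Now $\pi L(\nu)$ is the head of $\pi W(\nu)$ and the socle of $\pi\nabla(\nu)$, and it occurs once in each. Therefore $\Phi^0L'(\nu)\cong\pi L(\nu)$.

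Applying $\Phi^0$ to a composition series of $W'(\lambda)$ gives $[W(\lambda):L(\mu)]=[W'(\lambda):L'(\mu)]$, which is the stated formula. □

## 8 Proof of Theorems 2.4 and 2.2

We first treat a single cluster.

**Lemma 8.1.** *For all $s$ and $k$ there is $p_1(s,k)$ with the following property. Let $p\ge p_1(s,k)$, and let $\mu\preceq\lambda$ be finite sets of non-negative beads, of weight at most $k$, lying on at most $s$ runners. If $\mu$ is restricted, then $[W(\lambda):L(\mu)]$ is the same in characteristic $p$ as in the quantum case.*

*Proof.* We may assume that $p>s$. The empty runners have their origins in $[0,p)$.

Suppose that two consecutive origins differ by more than $(k+3)p$. Exchange each runner above this gap once with each runner below it, by successive exchanges of adjacent runners. Each exchange is a Scopes equivalence. It preserves decomposition numbers [Sc] and the canonical basis [LM, Theorem 20], so it preserves both numbers in (2). Up to a common translation, the total effect is to lower by $p$ all the origins above the gap, keeping the quotients unchanged.

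Repeating this, we reduce to the case where the number $N$ of beads is at most $N_1$ and all beads are at most $N_1p$, for some $N_1=N_1(s,k)$.

For fixed $N$ and large $p$, the simple modules with restricted highest weight have the same characters for $GL_N$ and for its quantum analogue [AJS], [Jan, II.H.12]. Every highest weight which concerns us has the form $\kappa_0+p\kappa_1$, with $\kappa_0$ restricted and $\kappa_1$ bounded in terms of $N_1$. For large $p$, the Weyl module of highest weight $\kappa_1$ is simple. The tensor product theorems of Steinberg and Lusztig then show that all the relevant simple characters agree. Hence so do the multiplicities. □

*Proof of Theorem 2.4.* Let $\mu$ be $p$-restricted and $m$-sparse. By (2), we must show that $[W(\lambda):L(\mu)]$ is the same in the two cases of §4.2, for every $\lambda$. By Corollary 4.5, we may assume that $\mu\preceq\lambda\preceq\mu^*$.

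Define windows successively. The left end of a window is the smallest movement of $\mu$ not yet covered, and its right end is the first cut which is not smaller. We have $n_y(\mu^*)\le n_y(\lambda)\le n_y(\mu)$ for all $y$, with equality at the cuts. Hence (W1) holds.

By Proposition 6.4, a window contains at most $T_3$ marks of $\mu$. Since it begins with a movement, all these marks lie on one component of $\Gamma_{T_3}$. Colour the window by that component. Origins are marks, so (W2) holds.

Let $J$ and $J'$ be windows with left ends $x$ and $x'$, and suppose that $J+p$ meets $J'$. Then $x+p\in J'$ or $x'-p\in J$. But $x+p$ is a mark of the runner of $x$, and $x'-p$ is a mark of the runner of $x'$. So $J$ and $J'$ have the same colour, and (W3) holds.

We now use Proposition 7.1 to split off the components one at a time. The hypotheses persist at each stage. Indeed, a runner which has been emptied has its origin in $[0,p)$, whereas all windows lie in $[p,\infty)$. In both cases of §4.2 we obtain
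$$[W(\lambda):L(\mu)]=\prod_{A}\,[W(\lambda_A):L(\mu_A)],$$
where $A$ runs over the components of $\Gamma_{T_3}$.

Each $A$ has at most $S(T_3)$ runners and carries weight at most $mS(T_3)$. It is a union of groups, so $\mu_A$ is restricted by Lemma 6.3. By Lemma 8.1, each factor is the same in the two cases once $p\ge p_0(m):=\max\bigl(3,\,p_1(S(T_3),mS(T_3))\bigr)$. □

*Proof of Theorem 2.2.* There is nothing to prove if $w=0$. If $w\geq 1$ and either $p<p_0(m)$ or $w>p/2$, the bound is at least $1$ for a suitable $C_m$. So assume that $p\ge p_0(m)$ and $w\le p/2$.

The number of $p$-regular partitions in the block equals the number of $(p-1)$-multi-partitions of $w$ [JK, §6.2]. By symmetry, the first component of a uniformly random $p$-multi-partition of $w$ is non-empty with probability at most $w/p$. So at least half of the partitions in the block are $p$-regular.

By Theorem 2.4, the conjugate of an exceptional partition is not $m$-sparse. The theorem now follows from Proposition 5.2, applied to the conjugate block. □
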